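\documentclass[reqno, a4paper, 11pt]{amsart}
\usepackage{amssymb, amsthm, amsmath}
\numberwithin{equation}{section}
\newcommand{\ma}{\mathbf}
\newcommand{\x}{\ma{x}}
\newcommand{\y}{\ma{y}}
\newcommand{\h}{\ma{h}}
\newcommand{\G}{\ma{G}}
\newcommand{\bv}{\ma{v}}
\newcommand{\bu}{\ma{u}}
\newcommand{\bk}{\ma{k}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ve}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\del}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\cf}{cf}
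\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{pro}{Proposition}
\theoremstyle{definition}
\newtheorem*{notat}{Notation}

\begin{document}
\title{Rational points on quintic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hasse principle and weak approximation for non-singular
quintic forms over $\Q$ in $55$ or more variables. The best earlier
result requires $61$ variables.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X\subset\mathbb{P}_\Q^{n-1}$ be a hypersurface of degree $d$, with
singular locus $\sing(X)$ and smooth locus $X_{\mathrm{ns}}$. The empty
set is given dimension $-1$. If $X$ is non-singular and $n>d\ge4$, then
$X$ is expected to satisfy the Hasse principle. Birch \cite{birch}
proved that it does so when $n>(d-1)2^d$, and much effort has since gone
into lowering this bound.

For non-singular cubic forms, Heath-Brown \cite{hb-10} and Hooley
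\cite{hooley-9} reached $10$ and $9$ variables. Bonolis, Browning, Glas
and Wang \cite{bbgw} have recently dealt with all cubic forms in $10$
variables. In higher degree, Browning and Heath-Brown \cite{bhb} handled
quartic forms in $41$ variables by following van der Corput differencing
with Poisson summation. Marmon and Vishe \cite{mv} lowered this to $30$,
and Browning and Prendiville \cite{bp} carried the method of \cite{bhb}
over to every degree. Diao and Wurzinger \cite{dw2} have now shown that
$2^{d+1}-3$ variables always suffice. For quintic forms, where Birch
needs $129$ variables and \cite{dw1} needs $101$, this gives $61$. We
shall remove a further six.

\begin{thm}\label{main}
Let $X\subset\mathbb{P}_\Q^{n-1}$ be a quintic hypersurface, with
$$
n-\dim\sing(X)\ge56.
$$
Then $X_{\mathrm{ns}}$ satisfies the Hasse principle and weak
approximation.
\end{thm}

This is a consequence of an asymptotic formula, in which the equation
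need not be homogeneous. Let $f\in\Z[x_1,\ldots,x_n]$ have degree $5$
and leading form $F$, and let $\omega:\R^n\to\R_{\ge0}$ be a non-zero
smooth function of compact support. Put
$$
A(q)=\frac1{q^n}\sumstar_{a\bmod q}\ \sum_{\x\bmod q}e_q(af(\x)),
\qquad
\mathfrak{I}(\gamma)=\int_{\R^n}\omega(\x)e(\gamma F(\x))\dd\x.
$$

\begin{thm}\label{asymp}
Suppose that $n\ge55$, that $F$ is non-singular, and that the Hessian
determinant of $F$ has no zero on the support of $\omega$. Then
$\mathfrak{S}=\sum_qA(q)$ and
$\mathfrak{I}=\int_\R\mathfrak{I}(\gamma)\dd\gamma$ converge absolutely,
and for some $\del>0$ we have
$$
\sum_{\substack{\x\in\Z^n\\f(\x)=0}}\omega(\x/P)
=\mathfrak{S}\mathfrak{I}P^{n-5}+O(P^{n-5-\del}).
$$
\end{thm}

We remain very far from the expected range $n\ge6$, and we have obtained
nothing new in degree $6$ or more.

\begin{notat}
We write $e(\al)=e^{2\pi i\al}$ and $e_q(\al)=e(\al/q)$. A star
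restricts a sum to reduced residues, and $c_q$ is the Ramanujan sum. The
cube-full part of $q$ is $\cf(q)=\prod_{p^j\|q,\,j\ge3}p^j$. Vectors are
measured in the maximum norm, $x\sim X$ means $X/2<x\le X$, and
$x_+=\max(x,0)$. We put $\partial_\h G=\h.\nabla G$ and
$\Delta_\y g(\x)=g(\x+\y)-g(\x)$, and abbreviate
$P^{-n}\sum_{\x\in\Z^n}$ to $\E$.

The parameter $P$ is large, $\LL=\log P$ and $N=P^5$. The constant
$\del>0$ is fixed and sufficiently small, while $\ve>0$ is arbitrarily
small and may vary. Implied constants may depend on $f,\omega,\del$ and
$\ve$. A \emph{weight} is a smooth function whose support and
derivatives are bounded independently of all other parameters. A
quantity is \emph{negligible} if it is $O_A(P^{-A})$ for every $A$. The
hypotheses of Theorem \ref{asymp} are in force until its proof is
complete.
\end{notat}

\section{Overview of the proof}

The sum in Theorem \ref{asymp} equals $\int_0^1S(\al)\dd\al$, where
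$$
S(\al)=\sum_{\x\in\Z^n}\omega(\x/P)e(\al f(\x)).
$$
For $B>1$ let
$$
\Lambda_B(\al)=\{(q,B(q\al-a)):q,a\in\Z\}.
$$
This lattice has determinant $B$, and we write $\hgt_B(\al)$ for its
first minimum. We call $\hgt(\al)=\hgt_N(\al)$ the \emph{height} of
$\al$. If $\hgt(\al)\le P^{2.1}$ then $\al=a/q+z$ for a unique reduced
fraction $a/q$ such that
\begin{equation}\label{eq:Z}
\hgt(\al)=qZ,\qquad Z=\max(1,N|z|).
\end{equation}
Conversely, \eqref{eq:Z} holds whenever $\al=a/q+z$ with $a/q$ reduced
and $qZ\le P^{2.1}$.

Given $T\ge1$, we always write
\begin{equation}\label{eq:M}
\begin{gathered}
M_1=\frac P{T^2},\quad M_2=\frac P{T^4},\quad M_3=\frac{P^2}{T^8},\quad
Q=M_1M_2M_3=\frac{P^4}{T^{14}},\\
N_1=N/M_1=P^4T^2,\qquad N_2=N_1/M_2=P^3T^6.
\end{gathered}
\end{equation}
Diao and Wurzinger \cite{dw2} difference with shifts divisible by
$m_1\sim M_1$ and $m_2\sim M_2$. This gives $S(\al)\ll P^nT^{-n}$ near
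fractions with denominator $m_1m_2p$, where $p\asymp M_3$ is prime. They
then bound the measure of the remaining $\al$ by a second moment. Both
ideas are basic to our work.

Numbers of height much less than $N/Q=PT^{14}$ are never close to such a
fraction, and because of them the second moment bound cannot be
improved. In \S\ref{s:cover} we show that the other exceptions are much
rarer. The argument uses a fourth moment, which we estimate by Young's
large sieve for rationals \cite{young}. It does not allow us to keep the
last factor of the denominator prime. Fortunately a twice differenced
quintic is cubic, so that the cubic exponential sum estimate of Browning
and Heath-Brown \cite{bhb} is available for general moduli. This is the
subject of \S\ref{s:vdc}.

The outcome is adequate for heights above $P^{2.051}$. Heights below
$P^{1.8945}$ are treated in \S\ref{s:poisson} by Poisson summation, with
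a Kloosterman refinement as in \cite{hb-10}. In between, neither method
suffices on its own. We therefore write
$$
\int_0^1S=\int_0^1SI+\int_0^1S(1-I),
$$
where $I$ is a sum of bumps at fractions with denominator $m_1m_2p$, in
the manner of Jutila \cite{jutila}. The first integral contains a
complete sum over numerators. In \S\ref{s:average} we carry this sum
through both differencing steps, as Heath-Brown \cite{hb-india} and
Marmon \cite{marmon2} do for congruences, and save a factor of almost
$Q^{1/2}$. In \S\ref{s:act} we choose $I$ so that $1-I$ is small on
average over the troublesome heights alone. The proofs are completed in
\S\S\ref{s:minor}--\ref{s:ss}.

\section{Preliminary results}

Let $\G=(G_1,\ldots,G_R)$ be forms in $n$ variables over a field, of
prescribed degrees between $2$ and $5$. Zero forms are allowed. Let
$\sing(\G)$ be the affine cone of common zeros at which the Jacobian has
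rank less than $R$, and let $t(\G)$ be its dimension. For integral forms
we write $t_\infty$ and $t_p$ for the values over $\Q$ and $\F_p$. Every
variety occurring below has degree $O(1)$.

Our first two results are \cite[Lemma 4]{bhb} and \cite[Lemma 1]{bhb}.
To obtain the form stated here, one applies the former after discarding
the primes with $\kappa_p\le\kappa_\infty$.

\begin{lem}\label{count}
Let $V_\infty\subseteq\A^n_\Q$ have codimension at least
$\kappa_\infty\ge0$. For each prime $p\mid s$ let
$V_p\subseteq\A^n_{\F_p}$ have codimension at least $\kappa_p$. Then the
number of integer points of $V_\infty$ in a cube of side $H\ge1$ which
reduce into every $V_p$ is
$$
\ll s^\ve\max_{\kappa\ge\kappa_\infty}
H^{n-\kappa}\prod_{p\mid s}p^{-(\kappa_p-\kappa)_+},
$$
the maximum being over integers.
\end{lem}

\begin{lem}\label{hess}
Let $G$ be a form of degree $4$ or $5$, in characteristic $0$ or $p>5$.
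Then $\{\h:t(\partial_\h G)\ge j\}$ is a closed cone of dimension at most
$n-j+t(G)$.
\end{lem}

Let $\sigma:\overline{\F}_p^{\,n}\to\{0,\ldots,n\}$ be such that each set
$\{\sigma\ge j\}$ lies on a variety of dimension at most $n-j+k$. Then
Lemma \ref{count} gives
\begin{equation}\label{eq:strat}
\sum_{|\h|\le H}H^{\sigma(\h)-n}\ll H^k\qquad(1\le H\le p).
\end{equation}
We also need an analogue of Lemma \ref{hess} for systems. Related
statements occur in \cite{hb-india,marmon1,marmon2}.

\begin{lem}\label{incidence}
In characteristic $0$, the set of $(\x,\h)$ with
$\x\in\sing(\G,\partial_\h\G)$ has dimension at most $n+t(\G)$.
\end{lem}

\begin{proof}
Put $t=t(\G)$. The pairs with $\x\in\sing(\G)$ are acceptable. Let $U$
be the set of the other zeros of $\G$. On the smooth $n$-dimensional
variety $U\times(\A^R\setminus\{\ma0\})$, consider the map
$\gamma(\x,\boldsymbol\la)=\sum\la_i\nabla G_i(\x)$, which never
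vanishes.

The fibres of $\gamma$ have dimension at most $t+1$. Indeed, in a fibre
$\boldsymbol\la$ is determined by $\x$, and $\x$ runs over a closed
subcone of $U$. If this cone had dimension $t+2$ or more, then cutting
by general hyperplanes would produce a complete curve in its
projectivisation. On that curve $\la_i$ would be a section of
$\mathcal{O}(1-\deg G_i)$, forcing $\boldsymbol\la=\ma0$.

The locus where $\ker\mathrm{d}\gamma$ has dimension $k$ has image of
dimension at most $n-k$, by \cite[Proposition III.10.6]{hart}. So the
locus itself has dimension at most $n-k+t+1$, and the union of all the
kernels has dimension at most $n+t+1$. Finally, if $\x\in U$ lies in
$\sing(\G,\partial_\h\G)$, then $(\h,\boldsymbol\mu)$ is in the kernel at
$(\x,\boldsymbol\la)$ for some $\boldsymbol\mu$ and some
$\boldsymbol\la\ne\ma0$. The freedom to scale
$(\boldsymbol\la,\boldsymbol\mu)$ saves one dimension.
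\end{proof}

\begin{lem}\label{katz}
Let $g_1,\ldots,g_R\in\F_p[x_1,\ldots,x_k]$ have leading forms $\G$ with
$t(\G)=0$, where $k\ge R+2$. Put
$$
K(\bv)=\sum_{\x\in\F_p^k}\big(p^R1_{\ma g(\x)=\ma0}-1\big)e_p(\bv.\x).
$$
Then $K(\bv)\ll p^{(k+R+1)/2}$ for all $\bv$, and
$K(\bv)\ll p^{(k+R)/2}$ outside a cone of dimension at most $k-1$.
\end{lem}

\begin{proof}
The variety $\ma g=\ma0$ has dimension $m=k-R$, and its projective
closure is a complete intersection with at most isolated singularities.
It therefore has $p^m+O(p^{(m+1)/2})$ points, by Hooley \cite{hooley}.
This settles the case $\bv=\ma0$. For $\bv\ne\ma0$, Katz \cite{katz}
bounds the sum of $e_p(\bv.\x)$ over the variety by $O(p^{(m+1+j)/2})$,
where $j$ is the dimension of the singular locus of the projective
scheme $\G=\ma0$, $\bv.\x=0$. We have $j=-1$ off the dual variety of
$\G=\ma0$. We always have $j\le0$, by the bound for the fibres of
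$\gamma$ above, which holds in every characteristic.
\end{proof}

The next result is of a familiar type; compare \cite{dw2,marmon1}.

\begin{lem}\label{short}
Let $p\ge P$ be a prime with $p\asymp P^2/H^2$, where $H\ge1$, and let
$w$ be a weight.
\begin{enumerate}
\item If $g\in\F_p[\x]$ has leading form $G$, then
$\E\,w(\x/P)e_p(g(\x))\ll H^{t(G)-n}$.
\item If $g_1,\ldots,g_R\in\F_p[\x]$ have leading forms $\G$, with
$t(\G)\le n-R-2$, then
$$
\E\,w(\x/P)\big(p^R1_{\ma g(\x)=\ma0}-1\big)\ll p^{R/2}H^{1+t(\G)-n}.
$$
\end{enumerate}
Here leading forms are taken in the prescribed degrees.
\end{lem}

\begin{proof}
Let $k=n-t$, which we may take to be positive. By Bertini's theorem, the
leading forms become non-singular on a general subspace of dimension
$k$. The bases for which this fails lie on a hypersurface of degree
$O(1)$, so there is a suitable basis of integer vectors of size $O(1)$.
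Only $O(P^{n-k})$ cosets of the lattice it generates meet the range of
summation. On each of them Poisson summation gives
$(P/p)^k\sum_\bv\widehat{w_0}(P\bv/p)K(\bv)$, for a weight $w_0$ and a
complete sum $K$. In case (1) this is $O(p^{k/2})$, by Deligne
\cite{deligne}. In case (2), Lemmas \ref{count} and \ref{katz} show that
it is
$$
\ll p^{(k+R)/2}\big(1+p^{1/2}\cdot P/p\big)\ll p^{(k+R)/2}H. \qedhere
$$
\end{proof}

We shall use van der Corput's inequality in the following shape. Suppose
that $H\ge1$ and $mH\le P$, that $\phi$ has period $m$ in each variable
and mean square $\|\phi\|^2$, and that $\psi$ is supported on
$|\x|\ll P$. Averaging over the shifts $\x\mapsto\x+m\h$ and applying
Cauchy's inequality, we get
\begin{equation}\label{eq:vdc}
|\E\,\phi(\x)\psi(\x)|^2\ll\frac{\|\phi\|^2}{H^n}
\sum_{|\h|\le H}\big|\E\,\psi(\x+m\h)\overline{\psi(\x)}\big|.
\end{equation}

We recall three facts about a plane lattice with determinant $B$ and
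first minimum $\la$. It has a basis $\bv_1,\bv_2$ with $|\bv_1|=\la$ and
$|\bv_1||\bv_2|\asymp B$. It has $O(Y^2/B+Y/\la)$ non-zero points of norm
at most $Y$. It has $O(1+A/B)$ primitive points in any rectangle of area
$A$ centred at the origin.

Finally, Young \cite{young} has proved that
\begin{equation}\label{eq:young}
\sum_{r\le L}\sum_{\substack{\chi\bmod r\\ \text{primitive}}}
\Big|\sum_{\substack{u_1u_2\le B\\(u_1,u_2)=1}}
a_{u_1,u_2}\chi(u_1)\overline\chi(u_2)\Big|^2
\ll(L^2+B)^{1+\ve}\sum|a_{u_1,u_2}|^2,
\end{equation}
for arbitrary complex coefficients indexed by positive integers
$u_1,u_2$.

\section{Estimating $S(\al)$: van der Corput differencing}\label{s:vdc}

Recall \eqref{eq:M}. We say that $\al$ is \emph{$T$-factorable} if there
are integers $m_1\sim M_1$ and $m_2\sim M_2$ such that
$\Lambda_{N_2}(m_1m_2\al)$ contains a primitive vector, of norm at most
$4M_3$, whose first coordinate $s>0$ satisfies
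\begin{equation}\label{eq:s}
8s^3\ge T^{36}\cf(s)^2.
\end{equation}

\begin{pro}\label{pointwise}
Let $P^{1/1000}\le T\le P^{1/10}$. If $\al$ is $T$-factorable then
$S(\al)\ll P^{n+\ve}T^{-n}$.
\end{pro}

\begin{proof}
For an integral form $G$ define
$$
\Theta(G;H)=\min_{\eta\ge t_\infty(G)}H^{\eta-n}
\prod_{p\mid s,\ p>5}p^{(t_p(G)-\eta)_+},
$$
where $\eta$ is an integer. We claim that
\begin{equation}\label{eq:theta}
\sum_{|\h|\le H}\Theta(\partial_\h G;H)\ll P^\ve H^n\Theta(G;H)
\end{equation}
when $G$ has degree $4$ or $5$. Write $t_v=t_v(G)$, and let $\eta$ attain
the minimum for $G$. There are $O(P^\ve)$ possibilities for the
collection of values $t'_v=t_v(\partial_\h G)$. By Lemmas \ref{count} and
\ref{hess}, each arises from
$$
\ll P^\ve H^{n-\kappa}\prod_pp^{-(t_p'-t_p-\kappa)_+}
$$
vectors $\h$, for some $\kappa\ge(t'_\infty-t_\infty)_+$. We may use
$\eta+\kappa$ in the definition of $\Theta(\partial_\h G;H)$. Since
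$$
(t'_p-\eta-\kappa)_+\le(t'_p-t_p-\kappa)_++(t_p-\eta)_+,
$$
the claim follows.

Put $H_1=T^2$ and $H_2=T^4$. Two applications of \eqref{eq:vdc} give
\begin{equation}\label{eq:twice}
|P^{-n}S(\al)|^2\ll H_1^{-n}\sum_{|\h_1|\le H_1}
\Big(H_2^{-n}\sum_{|\h_2|\le H_2}|\mathcal T|\Big)^{1/2}.
\end{equation}
Here $\mathcal T=\E\,w(\x/P)e(m_1m_2\al g(\x))$, for a non-negative
weight $w$, and
$$
g=(m_1m_2)^{-1}\Delta_{m_1\h_1}\Delta_{m_2\h_2}f\in\Z[\x].
$$
This polynomial has degree at most $3$ and cubic part
$G=\partial_{\h_1}\partial_{\h_2}F$. The coefficients of $P^{-3}g(P\x)$
are bounded by some $H\asymp T^6$.

We have $m_1m_2\al=b/s+z$ with $(b,s)=1$, where $s\le4M_3\le P^2$ and
$s|z|\le4M_3/N_2\le P^{-1}$. In this situation
\cite[Proposition 2]{bhb} gives
$$
\mathcal T\ll P^\ve\min_{t_\infty(G)\le\eta\le n}
(Ws^{-1/2})^{n-\eta}\prod_{p\mid s,\ p>5}p^{(t_p(G)-\eta)_+},
$$
where
$$
W=\frac sP\max\big(1,\sqrt{|z|HP^3}\big)+(\cf(s)H)^{1/3}.
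$$
(The bound is trivial if $G=0$.) From $HP^3\asymp N_2$ and \eqref{eq:s}
we find that $Ws^{-1/2}\ll T^{-4}$. Thus
$\mathcal T\ll P^\ve\Theta(G;H_2)$. We now apply \eqref{eq:theta} twice
in \eqref{eq:twice}, noting that
$\Theta(\,\cdot\,;H_2)\le\Theta(\,\cdot\,;H_1)^2$. The result is
$|P^{-n}S(\al)|^2\ll P^\ve\Theta(F;H_1)\ll P^\ve T^{-2n}$.
\end{proof}

\section{The frequency of large values}\label{s:cover}

We now examine the set of $\al\in[0,1]$ which are not $T$-factorable.
The first bound is that of Diao and Wurzinger \cite{dw2}.

\begin{lem}\label{second}
For $P^{3/40}\le T\le P^{1/10}$, the $\al$ which are not $T$-factorable
have measure $O(P^{-3+\ve}T^{28})$.
\end{lem}

\begin{proof}
Fix an even weight $W\ge0$, supported on $[-1,1]$, with integral $1$.
Let $r=m_1m_2p$ run over products of primes $m_1\sim M_1$, $m_2\sim M_2$
and $p\sim M_3$. The function
$$
\sum_r\sum_{(b,r)=1}W(N(\al-b/r))
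$$
vanishes unless $\al$ is $T$-factorable. Its $j$th Fourier coefficient
is $N^{-1}\widehat W(j/N)\sum_rc_r(j)$, and
$\sum_r|c_r(j)|\ll Q|j|^\ve$ for $j\ne0$. So its mean is
$\gg P^{-\ve}Q^2/N$ and its variance is $O(P^\ve Q^2/N)$. By Chebyshev's
inequality it vanishes on a set of measure $O(P^\ve N/Q^2)$.
\end{proof}

To go further we must know that multiplication seldom makes the height
small. Suppose that $P^{1/2}\le M\le P$ and $B\le N$. If $1\le R<B/M$
and $\hgt_{B/M}(m\al)\le R$ for a prime $m\sim M$, then $\Lambda_B(\al)$
has a vector of norm at most $MR$ whose first coordinate is a non-zero
multiple of $m$. Each vector serves $O(1)$ primes. Hence
\begin{equation}\label{eq:lift}
\#\{m\sim M\text{ prime}:\hgt_{B/M}(m\al)\le R\}
\ll M\Big(\frac{MR^2}B+\frac R{\hgt_B(\al)}\Big).
\end{equation}

\begin{lem}\label{all}
Let $T=P^{1/22-\del}$. Then every $\al$ with
$\hgt(\al)\ge P^{1+3\del}T^{14}$ is $T$-factorable.
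\end{lem}

\begin{proof}
By \eqref{eq:lift} there is a prime $m_1\sim M_1$ with
$\hgt_{N_1}(m_1\al)>P^{1+2\del}T^{14}$. Since
$M_2(P^{1+\del}T^{14})^2/N_1=P^{-20\del}$, there is then a prime
$m_2\sim M_2$ with
$$
\hgt_{N_2}(m_1m_2\al)>P^{1+\del}T^{14}=P^\del N_2/M_3.
$$
So $\Lambda_{N_2}(m_1m_2\al)$ has a basis of norm $O(P^{-\del}M_3)$, and
it has $\gg M_3^2/N_2=P^{22\del}$ primitive vectors of norm at most
$M_3$. Only $O(P^{21\del})$ of these have first coordinate
$|s|\le P^{-\del}M_3$. The others satisfy $|s|\ge T^{36}$, which implies
\eqref{eq:s}.
\end{proof}

\begin{lem}\label{fourth}
For $P^{1/22}\le T\le2P^{3/40}$, the $\al$ with
$\hgt(\al)\ge P^{1+3\del}T^{14}$ which are not $T$-factorable have
measure $O(P^{-5+\ve}T^{54})$.
\end{lem}

\begin{proof}
Put $Q_1=M_2M_3$ and
$$
J=Q_1^2/N_1=P^2T^{-26},\qquad D=P^3T^{-30}\LL^{-3},
$$
so that $P^{1/20}\ll J\le M_2$. Call $\be$ \emph{good} if
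$\Lambda_{N_1}(\be)$ has a primitive vector of norm at most $2Q_1$ whose
first coordinate $q$ exceeds $Q_1\LL^{-2}$, has $\cf(q)\le D$, and has a
prime factor $m_2\sim M_2$. If $m_1\al$ is good for some $m_1\sim M_1$,
then $\al$ is $T$-factorable, with $s=q/m_2$. Let $\mathcal F$ be the set
of $\be$ modulo $1$ which are not good and satisfy
$$
\hgt_{N_1}(\be)>P^{1+\del}T^{14}=P^\del N_1/Q_1.
$$
Our main task is to show that
\begin{equation}\label{eq:F}
\meas\mathcal F\ll P^\ve J^{-2}.
\end{equation}

For $\be\in\mathcal F$ choose a basis $\bv_1,\bv_2$ of
$\Lambda_{N_1}(\be)$ with $|\bv_i|\sim A_i$, where the $A_i$ are powers
of $2$ with $A_1A_2\asymp N_1$ and $A_i\ll P^{-\del}Q_1$. We may regard
the $A_i$ as fixed, at the cost of a factor $\LL$. Write
$\bv_i=(u_i,N_1(u_i\be-b_i))$ with $u_i>0$. Then $u_1b_2-u_2b_1=\pm1$.
So $u_1,u_2$ are coprime, and they determine $b_i$ modulo $u_i$ up to
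sign. Since $N_1\le u_1A_2+u_2A_1$, we have $u_i\gg A_i$ for some $i$,
and then $\be-b_i/u_i\ll1/N_1$. Each pair $\bu=(u_1,u_2)$ therefore
accounts for a set of $\be$ of measure $O(1/N_1)$.

Let $\mathcal K$ be the set of coprime pairs $\bk$ with
$1\le k_i\le Q_1/A_i$. We have $\#\mathcal K\asymp J$ and
$k_i\ll P^{-\del}J$. The vectors $k_1\bv_1+k_2\bv_2$ are primitive, have
norm at most $2Q_1$, and have first coordinate $\bk.\bu$. For a prime
$m\sim M_2$ let $X_m$ be the number of $\bk\in\mathcal K$ with
$m\mid\bk.\bu$. These are primitive points of a lattice of determinant
$m$, so that $X_m\ll1$. Moreover $\sum_mX_m\ll J$. Since $m\nmid k_1k_2$,
we have
$$
X_m=\frac{\#\mathcal K}{m-1}1_{m\nmid u_1u_2}+X'_m,\qquad
X'_m=\sum_{\substack{\chi\bmod m\\\chi\ne\chi_0}}
a_\chi\chi(u_1)\overline\chi(u_2),
$$
where $a_\chi=(m-1)^{-1}\sum_\bk\chi(-k_1)\overline\chi(k_2)$. By
orthogonality,
$$
\sum_m\sum_\chi|a_\chi|^2\ll\frac1{M_2}
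\#\{m,\bk,\bk':m\mid k_1k_2'-k_2k_1'\}\ll J+\frac{J^2}{M_2}\ll J.
$$
Now expand $(\sum_mX'_m)^2$. The diagonal terms contribute
$O(\sum_m|X'_m|)=O(J)$. The others form a linear combination of
primitive characters to moduli $mm'\le M_2^2$, and the squares of its
coefficients have sum $O(J^2)$. Since $M_2^4\le N_1$, the dual of
\eqref{eq:young} yields
$$
\sum_\bu\Big|\sum_mX'_m\Big|^4\ll P^\ve N_1J^2.
$$
Thus $\sum_mX_m\gg J/\LL$ for all but $O(P^\ve N_1J^{-2})$ pairs $\bu$.
Outside a set of $\be$ of measure $O(P^\ve J^{-2})$, we have found
$\gg J/\LL$ primitive vectors whose first coordinate $q$ has a prime
factor $m\sim M_2$. Only $O(J\LL^{-2})$ of them have
$q\le Q_1\LL^{-2}$.

It remains to control $\cf(q)$. Let $Y(\be)$ count the primitive vectors
of norm at most $2Q_1$ with $q>Q_1\LL^{-2}$ and $\cf(q)>D$. There are
$O(Q_1D^{-2/3})=O(P^{1+\ve}T^8)$ such integers $q$. Two distinct vectors
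correspond to fractions $b/q$ and $b'/q'$ with $0<|qb'-q'b|\ll J$. Given
$q$ and $q'$, there are $O(J/(q,q'))$ values for this determinant, and
each leaves at most $(q,q')$ values for $b$ modulo $q$. These confine
$\be$ to an interval of length $O(\LL^2/N_1)$. Hence
$$
\int_0^1Y(\be)(Y(\be)-1)\dd\be\ll P^\ve(PT^8)^2J/N_1=P^\ve T^{-12}.
$$
So $Y(\be)\le J\LL^{-2}$ outside a set of measure $O(J^{-2})$. This
proves \eqref{eq:F}.

Let $\al$ be as in the lemma, and let $\pi_1$ be the number of primes
$m\sim M_1$. By \eqref{eq:lift} we have $m\al\in\mathcal F$ for at least
half of them. Let $\phi$ be the indicator function of $\mathcal F$. The
$j$th Fourier coefficient of $\sum_m\phi(m\al)$ is
$\sum_{m\mid j}\widehat\phi(j/m)$, and this sum has $O_A(1)$ terms when
$0<|j|\le P^A$. Since $\mathcal F$ is a union of $P^{O(1)}$ intervals,
larger $j$ contribute $O(P^{-10})$ to Parseval's identity, once $A$ is
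large enough. The variance of $\sum_m\phi(m\al)$ is therefore
$O(P^\ve\pi_1J^{-2})$, while its mean is $o(\pi_1)$. It follows that our
set of $\al$ has measure
$$
\ll P^\ve M_1^{-1}J^{-2}=P^{-5+\ve}T^{54}. \qedhere
$$
\end{proof}

These lemmas combine to give the following result, in which
$R_2=P^{2.051}$.

\begin{pro}\label{large}
There is a function $E\ge0$, with $\int_0^1E\ll P^{-5.01}$, such that
$$
P^{-n}|S(\al)|\le E(\al)+P^{20\del}
\Big(\frac{\hgt(\al)}P\Big)^{-55/14}1_{\hgt(\al)\le R_2}
$$
whenever $\hgt(\al)\ge P^{33/20}$.
\end{pro}

\begin{proof}
Put $E(\al)=P^{-n}|S(\al)|$ if $\hgt(\al)\ge P^{33/20}$ and this exceeds
the second term, and $E(\al)=0$ otherwise. When $E(\al)>0$, write
$E(\al)=P^\del\tau^{-55}$. By Proposition \ref{pointwise}, $\al$ is not
$T$-factorable for any $T>\tau$ in the range of that result. In
particular $\tau\ge P^{1/22-\del}$, by Lemma \ref{all}.

If $\tau<P^{3/40}$ then $\hgt(\al)\ge P^{1+4\del}\tau^{14}$, by the
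definition of $E$. We may thus apply Lemma \ref{fourth} with
$T=P^{1/22}$ when $\tau<P^{1/22}$, and to dyadic ranges $T/2\le\tau<T$
beyond this. These $\al$ contribute $O(P^{-5-1/22+57\del})$ to $\int E$.
By Lemma \ref{second}, those with $P^{3/40}\le\tau<P^{1/10}$ contribute
$O(P^{-3-81/40+2\del})$. The rest contribute $O(P^{-11/2+\del})$.
\end{proof}

\section{Estimating $S(\al)$: Poisson summation}\label{s:poisson}

Write $q=q_1q_2q_3$, where $q_1$ is the product of the primes exactly
dividing $q$, and $q_3=\cf(q)$. Recall that $Z=\max(1,N|z|)$.

\begin{lem}\label{kloos}
With $R=qZ$, we have
$$
\sumstar_{a\bmod q}S(a/q+z)\ll P^nq^{1+\ve}
\Big(\frac R{P^2}+\frac{q_3}R\Big)^{n/2}
\min\Big(1,\,q_1^{-1/2}+\frac{q_3^{1/2}P}R\Big).
$$
\end{lem}

\begin{proof}
By Poisson summation,
\begin{equation}\label{eq:poisson}
S(a/q+z)=(P/q)^n\sum_{\bv\in\Z^n}S_{a,q}(\bv)
\int\omega(\x)e\big(zf(P\x)-P\bv.\x/q\big)\dd\x,
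\end{equation}
where $S_{a,q}(\bv)=\sum_{\x\bmod q}e_q(af(\x)+\bv.\x)$. Put $V=R/P$. In
view of our hypothesis on the Hessian, stationary phase and integration
by parts \cite[Chapter VIII]{stein} bound the integral by
\begin{equation}\label{eq:int}
O\big(Z^{-n/2}(1+|\bv|/V)^{-n-1}\big).
\end{equation}

The sum $S_{a,q}(\bv)$ factors over prime powers, with $a$ and $\bv$
multiplied by units. The factors modulo $p$ and $p^2$ exhibit
square-root cancellation, by \cite[Lemma 7]{bhb}. After summation over
$a$, Lemma \ref{katz} bounds the factor modulo $q_1$ by
$O(q_1^{(n+1)/2+\ve}\rho(\bv)^{1/2})$. Here $\rho(\bv)$ is the product of
the $p\mid q_1$ for which $\bv$ lies on the exceptional cone.

For the cube-full part we follow \cite[Lemmas 11 and 14]{bhb}. Write
$q_3=c^2d$ with $d$ square-free, so that $d\mid c$. Substitute
$\x=\bu+c\y$, with $\bu$ modulo $c$ and $\y$ modulo $cd$. The sum over
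$\y$ vanishes unless $c\mid a\nabla f(\bu)+\bv$, and it is then $c^n$
times a Gauss sum modulo $d$. Therefore
$$
|S_{a,q_3}(\bv)|\le q_3^{n/2}
\sum_{\substack{\bu\bmod c\\c\,\mid\,a\nabla f(\bu)+\bv}}\mu_d(\bu)^{1/2},
$$
where $\mu_d(\bu)$ is the size of the kernel of $\nabla^2f(\bu)$ modulo
$d$. For large $p$ the variety $\nabla^2f(\bu)\y=\ma0$ has dimension at
most $n$, by \cite[Lemma 3]{bhb}. Hence
$\sum_{\bu\bmod c}\mu_d(\bu)\ll c^{n+\ve}$.

Let $\bv$ run over a fixed class modulo $c$ in a cube of side $V$, and
put $B=1+V/c$. By Lemma \ref{count}, a given $r\mid q_1$ divides
$\rho(\bv)$ for $O(q^\ve B^n(r^{-1}+B^{-1}))$ vectors. So
$\sum\rho(\bv)^{1/2}\ll q^\ve B^n(1+q_1^{1/2}/B)$. On summing over $\bu$
and over cubes, we obtain the bound
$$
(P/q)^nZ^{-n/2}q^{n/2+1+\ve}(V+c)^n\big(q_1^{-1/2}+B^{-1}\big),
$$
which suffices.
\end{proof}

\begin{pro}\label{low}
Let $R_0=P^{1.8945}$. Then
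$$
\sum_q\int_{P^{1/10}<qZ\le R_0}
\Big|\sumstar_{a\bmod q}S(a/q+z)\Big|\dd z\ll P^{n-5-\del}.
$$
\end{pro}

\begin{proof}
Consider a range $qZ\sim R$, in which $q\le R$ and $|z|\le R/(qN)$. For
$q_3\le R^{19/20}$ we use Lemma \ref{kloos}. We have
$\sum_{q\le R}q_1^{-1/2}\ll R^{1/2+\ve}$, and $O(RY^{-2/3})$ integers
$q\le R$ have $q_3>Y$. The contribution is therefore
$$
\ll P^{n-5+\ve}\Big(RP\,(R/P^2)^{55/2}+R^{41/30-11/8}\Big).
$$
This is acceptable, since $1.8945<36/19$ and $41/30<11/8$.

The $\al$ with $q_3>R^{19/20}$ have measure $O(R^{41/30}/N)$. If
$R\le2P^{33/20}$ we take $T=R^{19/720}$, so that $R\le M_3$ and
$q\ge T^{36}$. Then $\al$ is $T$-factorable, with $s=q$ and any primes
$m_i\sim M_i$ not dividing $q$. Proposition \ref{pointwise} gives
$S(\al)\ll P^nR^{-1.45}$. If $R>2P^{33/20}$, Proposition \ref{large}
gives $S(\al)\ll P^n(E(\al)+R^{-1.5})$. Both bounds are acceptable.
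\end{proof}

\section{Differencing with a sum over numerators}\label{s:average}

From now on we fix $T$ by $T^{14}=P^{0.894}$, and put $H_1=T^2$ and
$H=T^4$. Thus
\begin{gather*}
M_1=P^{0.8722\ldots},\quad M_2=P^{0.7445\ldots},\quad
M_3=P^{1.4891\ldots},\\
H=P^{0.2554\ldots},\qquad Q=P^{3.106}.
\end{gather*}
Let $m_1\sim M_1$ be an integer, and let $m_2\sim M_2$ and $p\sim M_3$ be
primes. Note that $H^5\le p\le H^6$. We write
$\nu_m(\x)=m1_{m\mid f(\x)}$ and $\psi(\x)=c_p(f(\x))=\nu_p(\x)-1$.

\begin{pro}\label{average}
For any weight $w$ we have
$$
\E\,w(\x/P)\nu_{m_1m_2}(\x)\psi(\x)\ll(m_1,m_2)Q^{1/2}T^{1-n}.
$$
\end{pro}

In the rest of this section dimensions are taken over $\F_p$. Put
$$
\tau(\h)=t(\partial_\h F),\qquad
\sigma(\h)=\max\{\tau(\h),\,t(F,\partial_\h F)\}.
$$
Lemma \ref{incidence}, applied to $F$ and to all the pairs
$(F,\partial_\h F)$, is a first-order statement about the fixed form
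$F$. It therefore holds over $\overline\F_p$, since $p$ is large.
Together with Lemma \ref{hess}, it shows that $\{\sigma\ge j\}$ has
dimension at most $n-j$.

For $\y_i=m_i\h_i$ let $\Omega=(\ma0,\y_1,\y_2,\y_1+\y_2)$, and consider
$$
C(\h_1,\h_2)=\E\,w(\x/P)\prod_{\y\in\Omega}\psi(\x+\y),
$$
where the weight may depend on $\h_1$ and $\h_2$.

\begin{lem}\label{four}
For every $\h_1$ we have
$\sum_{|\h_2|\le H}|C(\h_1,\h_2)|\ll p^2H^{1+\sigma(\h_1)}$.
\end{lem}

\begin{proof}
On opening the Ramanujan sums we meet the polynomials
$$
b_0f+b_1\Delta_{\y_1}f+b_2\Delta_{\y_2}f+b_3\Delta_{\y_1}\Delta_{\y_2}f,
$$
each non-zero $\ma b\in\F_p^4$ occurring at most once. So Lemma
\ref{short}(1) gives
\begin{equation}\label{eq:crude}
C\ll p^4H^{-n}+p\sum_{(b_1,b_2)\ne(0,0)}H^{\tau(b_1\h_1+b_2\h_2)-n}
+pH^{t(\partial_{\h_1}\partial_{\h_2}F)-n}.
\end{equation}
By Lemma \ref{hess} and \eqref{eq:strat}, the sum of this over $\h_2$ is
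$O(p^4+p^2H^{\tau(\h_1)})$. As $p\le H^6$, this suffices when
$\tau(\h_1)\ge11$. Suppose then that $\tau(\h_1)\le10$, and write
$\sigma=\sigma(\h_1)$.

Now expand $C$ using $\psi=\nu_p-1$. For each non-empty subfamily of
$\Omega$, the congruences $f(\x+\y)\equiv0$ are equivalent to a system
whose leading forms $\G$ are one of
$$
F,\qquad(F,\partial_\y F),\qquad(F,\partial_{\h_1}F,\partial_{\h_2}F),
\qquad
(F,\partial_{\h_1}F,\partial_{\h_2}F,\partial_{\h_1}\partial_{\h_2}F),
$$
where $\y$ is $\y_1$, $\y_2$ or $\y_1\pm\y_2$. For the first, second and
fourth types, the pairs $(\x,\h_2)$ with $\x\in\sing(\G)$ have dimension
at most $n+\sigma$, either trivially or by Lemma \ref{incidence}. For
the third type, $\x$ is singular for $(F,\partial_{\h_1}F)$ or for some
$(F,\partial_{\h_2+\la\h_1}F)$, so the dimension is at most
$n+\sigma+1$. Hence $\sum_{\h_2}H^{t(\G)-n}$ is $O(H^{\sigma+1})$ for the
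third type and $O(H^\sigma)$ for the others.

Let $\mathcal D$ be the set of $|\h_2|\le H$ for which one of these
systems has $t(\G)\ge n-5$. Then $\#\mathcal D\ll H^{\sigma+6}$. For
$\h_2\notin\mathcal D$, Lemma \ref{short}(2) applies to every non-empty
subfamily, and the main terms in the expansion cancel. These $\h_2$
contribute
$$
\ll p^2H^{1+\sigma}+p^{3/2}H^{2+\sigma}\ll p^2H^{1+\sigma}.
$$

For $\h_2\in\mathcal D$ we return to \eqref{eq:crude}. The closed cone
$\{\tau\ge11\}$ does not contain $\h_1$, so it contains $\h_2+\la\h_1$
for only $O(1)$ values of $\la$. On writing
$\tau^*(\h_2)=\max_\la\tau(\h_2+\la\h_1)$, we get
$$
C\ll p^4H^{-n}+p^3H^{10-n}+p^2H^{\tau^*(\h_2)-n}+p
\ll p^2H^{\tau^*(\h_2)-n}+p.
$$
The set $\{\tau^*\ge j\}$ has dimension at most $n-j+1$. So $\mathcal D$
contributes $O(p^2H+pH^{\sigma+6})$, which suffices because $p\ge H^5$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{average}]
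Call the sum $U$. The mean of $\nu_m$ is $\sum_{q\mid m}A(q)$. This is
$O(1)$ by Lemma \ref{series} below, whose proof does not use the present
section. Hence $\|\nu_m\|^2\ll m$.

Suppose first that $m_2\nmid m_1$. Then \eqref{eq:vdc}, with
$\phi=\nu_{m_1}$, gives
$$
|U|^2\ll m_1H_1^{-n}\sum_{|\h_1|\le H_1}|U(\h_1)|.
$$
Here $U(\h_1)=\E\,w_1(\x/P)\phi_1(\x)\psi(\x)\psi(\x+\y_1)$ for some
weight $w_1$, where $\phi_1(\x)=\nu_{m_2}(\x)\nu_{m_2}(\x+\y_1)$. If
$\h_1\ne\ma0$ then $m_2\nmid\y_1$. So $F$ and $\partial_{\y_1}F$ are
coprime modulo $m_2$, and $\|\phi_1\|^2\ll m_2^2$. A second use of
\eqref{eq:vdc}, followed by Lemma \ref{four}, now shows that
$$
U(\h_1)\ll m_2pH_1^{1+\sigma(\h_1)-n}.
$$

For $\h_1=\ma0$ we have $\phi_1=m_2\nu_{m_2}$ and
$\psi^2=(p-2)\psi+p-1$. Moreover \eqref{eq:vdc} and Lemma
\ref{short}(1) give
$$
|\E\,w_1(\x/P)\nu_{m_2}(\x)\psi(\x)|^2\ll\frac{m_2}{H^n}
\sum_{|\h|\le H}\big(p^2H^{-n}+pH^{\tau(\h)-n}\big)\ll1.
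$$
Thus $U(\ma0)\ll m_2p$. Summing over $\h_1$ by means of
\eqref{eq:strat}, we obtain $|U|^2\ll QH_1^{1-n}$, as required.

If $m_1=m'm_2$ then $m'<m_2$, and
$$
\nu_{m_1m_2}(\x)=\nu_{m'}(\x)\sum_{b\bmod m_2^2}e(bf(\x)/m_2^2).
$$
We repeat the argument for each $b$, with $\phi=\nu_{m'}$. The function
$\phi_1=e(b\Delta_{\y_1}f/m_2^2)$ has period $m_2$ and modulus $1$, for
every $\h_1$. Hence $U\ll m_2^2(m'p)^{1/2}T^{1-n}\ll m_2Q^{1/2}T^{1-n}$.
\end{proof}

\section{Activation of the circle method}\label{s:act}

Let $W$ be as in the proof of Lemma \ref{second}. Fix a real weight $v$,
supported on $[1/2,1]$, such that
$$
\int v(x)\dd x=0,\qquad\int xv(x)\dd x=1.
$$
With $m_1,m_2,p$ ranging as in \S\ref{s:average}, define
$$
\theta(r)=\frac1L\sum_{r=m_1m_2p}v(m_1/M_1),
$$
where $L\asymp Q^2\LL^{-2}$ is chosen so that $\sum_rr\theta(r)=1$. Then
$\theta(r)\ll P^\ve Q^{-2}$, and $\sum_r\theta(r)$ is negligible. Our
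approximation to the constant function $1$ is
$$
I(\al)=\frac NL\sum_{m_1,m_2,p}v\Big(\frac{m_1}{M_1}\Big)
\sum_{b\in\Z,\ p\nmid b}W\Big(N\Big(\al-\frac b{m_1m_2p}\Big)\Big).
$$

\begin{lem}\label{SI}
We have $\int_0^1S(\al)I(\al)\dd\al\ll P^{n-5.001}$.
\end{lem}

\begin{proof}
The integral equals
$$
\frac{P^n}L\sum_{m_1,m_2,p}v\Big(\frac{m_1}{M_1}\Big)
\E\,\omega(\x/P)\widehat W(f(\x)/N)\nu_{m_1m_2}(\x)c_p(f(\x)).
$$
The mean of $(m_1,m_2)$ over $m_1$ is $O(1)$. So Proposition
\ref{average} gives the bound $P^{n+\ve}Q^{-1/2}T^{-54}$, and
$Q^{1/2}T^{54}=P^{5.0012\ldots}$.
\end{proof}

Put $R_1=N/(2Q)=\frac12P^{1.894}$, so that $R_1<R_0<R_2$.

\begin{lem}\label{local}
We have $I(\al)\ll P^\ve$, and $I(\al)$ is negligible if
$\hgt(\al)<R_1$. On the set $R_1\le\hgt(\al)\le R_2$ there is a function
$I_0\ll P^\ve$ with the following properties.
\begin{enumerate}
\item $I_0(a/q+z)$ depends only on $q$ and $z$.
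\item $I_0(\al)-1$ is negligible if $\hgt(\al)>R_0$.
\item The integral of $|I-I_0|$ over the part of this set with
$\hgt(\al)\sim R$ is $O(P^{-2/7+\ve}R^2/N)$.
\end{enumerate}
\end{lem}

\begin{proof}
Each fraction $b/r$ contributing to $I(\al)$ gives a point of
$\Lambda_N(\al)$ of norm at most $Q$. If $\hgt(\al)\ge R_1$ there are
$O(Q^2/N)$ such points, whence $I(\al)\ll P^\ve$.

Now let $\al=a/q+z$ have height $qZ\le R_2$. We sort the fractions
according to $k=ar-bq$, which satisfies $|k|\le qZ/R_1$. If $k=0$ then
$p\mid q$, because $p\nmid b$. Since $q/p\le P^{0.57}<m_2$, these terms
are exactly those in which $q/p$ divides $m_1$. Their sum is negligible,
because $\int v=0$. This deals with heights below $R_1$.

Suppose that $qZ\ge R_1$. If $Z>P^{2/7}$ we take $I_0=1$. The $\al$ of
this kind with $qZ\sim R$ have measure $O(P^{-2/7}R^2/N)$, which is
acceptable. Assume henceforth that $Z\le P^{2/7}$. The condition
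$p\nmid b$ may be dropped, since a term with $p\mid b$ would force
$\hgt(\al)\le M_1M_2<R_1$. Up to a negligible error, we therefore have
\begin{equation}\label{eq:I}
I(\al)=\frac Nq\sum_{k\ne0}\sum_{j\bmod q}e_q(-jk\overline a)
\sum_r\theta(r)e_q(jr)W\Big(Nz+\frac{Nk}{qr}\Big).
\end{equation}
We let $I_0$ be the contribution from $j=0$, so that (1) holds. There
are $O(qZQ/N)$ values of $k$, and each confines $r$ to an interval of
length $O(Q/Z)$. Hence $I_0\ll P^\ve$.

To prove (2) we restore the negligible term $k=0$ in $I_0$, and apply
Poisson summation in $k$. This produces
$$
\sum_{\ell\in\Z}\sum_rr\theta(r)\widehat W(\ell qr/N)e(\ell qrz).
$$
The term $\ell=0$ is $1$, and the terms with $|\ell|qQ/N>P^\del$ are
negligible. If any other term exists when $qZ>R_0$, then $Z=N|z|$. Its
frequency in the variable $m_1$ is $\xi=\ell qzm_2p$, and
$$
P^{0.0005}M_1^{-1}\ll|\xi|\ll P^\del ZM_1^{-1}\ll P^{-1/2}.
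$$
So the smooth sum over $m_1$ is negligible.

To prove (3) we may restrict to $q\sim q_*$ and $Z\sim Z_*$, where
$q_*Z_*\asymp R$. On the support of $\theta$ we can write
$$
W\Big(Nz+\frac{Nk}{qr}\Big)=\int\Phi(\xi)e(r\xi)\dd\xi,\qquad
\Phi(\xi)\ll_A\frac Q{Z_*}\Big(1+\frac{Q|\xi|}{Z_*}\Big)^{-A},
$$
uniformly in $k,q$ and $z$. Put
$\widehat\theta(\xi)=\sum_r\theta(r)e(r\xi)$ and
$$
B_q(\xi)=\sum_{0<j<q}|\widehat\theta(j/q+\xi)|^2.
$$
Cauchy's inequality and Parseval's identity give
$$
\sumstar_{a\bmod q}\Big|\sum_{0<j<q}e_q(-jk\overline a)
\widehat\theta(j/q+\xi)\Big|\le q(k,q)^{1/2}B_q(\xi)^{1/2}.
$$
We sum over $0<|k|\ll QR/N$ and integrate over $z\ll Z_*/N$. Apart from a
negligible term, the integral in (3) is then
\begin{equation}\label{eq:B}
\ll P^\ve\frac{Z_*QR}N\max_{|\xi|\le P^\del Z_*/Q}
\Big(q_*\sum_{q\le q_*}B_q(\xi)\Big)^{1/2}.
\end{equation}

Write $j/q=j_0/q_0$ in lowest terms. If $1<q_0\le P^{4/7}$ then $q_0$ is
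coprime to $m_2p$, and
$$
\|(j_0/q_0+\xi)m_2p\|\ge P^{-4/7}-P^\del Z_*/M_1\gg P^{-4/7}.
$$
In this case the sum over $m_1$ makes $\widehat\theta(j_0/q_0+\xi)$
negligible. For $q_0\sim Y$ with $P^{4/7}<Y\ll R_2$, each fraction occurs
$O(q_*/Y)$ times. By the classical large sieve, these contribute
$$
\ll\frac{q_*}Y(Q+Y^2)\sum_r|\theta(r)|^2\ll P^{-4/7+\ve}\frac{q_*}{Q^2}
$$
to $\sum_qB_q(\xi)$. On inserting this into \eqref{eq:B} we obtain (3).
\end{proof}

\section{Treatment of the minor arcs}\label{s:minor}

Let $\mathfrak M$ be the set of $\al$ modulo $1$ with
$\hgt(\al)\le P^{1/10}$.

\begin{lem}\label{minor}
We have
$\int_0^1S(\al)\dd\al=\int_{\mathfrak M}S(\al)\dd\al+O(P^{n-5-\del/2})$.
\end{lem}

\begin{proof}
Extend $I_0$ by $0$ to heights below $R_1$ and by $1$ to heights above
$R_2$, and write
$$
1=I+(I_0-I)+(1-I_0).
$$
Lemma \ref{SI} deals with the first term. By Proposition \ref{large} and
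Lemma \ref{local}, the second contributes
$$
\ll P^{n-5.01+\ve}+P^{n-5+21\del}\max_{R\ge R_1}
(R/P)^{-55/14}R^2P^{-2/7}.
$$
The maximum is $(P^{51}R_1^{-27})^{1/14}\ll P^{-0.009}$. The third term
is negligible at heights above $R_0$, and it equals $1$ on
$\mathfrak M$. In between it is $O(P^\ve)$ and independent of the
numerator $a$, so that Proposition \ref{low} applies.
\end{proof}

\section{Treatment of the major arcs}\label{s:major}

On $\mathfrak M$ the terms $\bv\ne\ma0$ in \eqref{eq:poisson} are
negligible, and $zf(P\x)=NzF(\x)+O(P^{-9/10})$. Since $\mathfrak M$ has
measure $O(P^{1/5}/N)$, it follows that
$$
\int_{\mathfrak M}S(\al)\dd\al=P^{n-5}\sum_{q\le P^{1/10}}A(q)
\int_{|\gamma|\le P^{1/10}/q}\mathfrak I(\gamma)\dd\gamma
+O(P^{n-5.7}).
$$
We have $\mathfrak I(\gamma)\ll(1+|\gamma|)^{-n/2}$, as in
\eqref{eq:int}. By Lemma \ref{series} the sum over $q$ is
$\mathfrak S\mathfrak I+O(P^{-1/100})$. Together with Lemma \ref{minor},
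this proves Theorem \ref{asymp}.

As usual (see \cite[\S\S6--7]{birch}), absolute convergence implies that
$\mathfrak S>0$ if $f$ has a non-singular zero in $\Z_p^n$ for every
$p$. Likewise $\mathfrak I>0$ if $\omega$ is positive at a non-singular
real zero of $F$.

\begin{proof}[Proof of Theorem \ref{main}]
Let $X$ be defined by $F$. Suppose that points
$x_v\in X_{\mathrm{ns}}(\Q_v)$ are given at all places, and that they are
to be approximated on a finite set $\Sigma$ containing $\infty$.

Assume first that $X$ is non-singular, so that $n\ge55$. The map
$\nabla F$ is finite, so its differential is injective on the tangent
space at a general point of the cone $F=0$. By Euler's identity, the
kernel of the Hessian matrix lies in that tangent space. Thus the Hessian
determinant does not vanish identically on $X$. After moving $x_\infty$
slightly, we may choose $\omega$ as in Theorem \ref{asymp}, supported
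close to a representative of $x_\infty$ and positive there. Let $M$ be a
large power of the product of the primes in $\Sigma$. Choose
$\x_0\in\Z^n$ congruent modulo $M\Z_p$ to a primitive representative of
$x_p$, for each $p\in\Sigma$. For $f(\x)=F(\x_0+M\x)$ we have
$\mathfrak S\mathfrak I>0$, and Theorem \ref{asymp} supplies the required
rational point.

In general we use induction on $\dim\sing(X)$. For all large $p$, every
hyperplane section of $X$ modulo $p$ has a singular locus of dimension at
most $\dim\sing(X)+1$, by the bound for fibres in the proof of Lemma
\ref{incidence}. Such a section is geometrically integral, and so has a
non-singular $\F_p$-point by the Lang--Weil estimate. We enlarge $\Sigma$
to contain the other primes. For each $v\in\Sigma$ take a hyperplane
meeting $X$ transversally at $x_v$. By Bertini's theorem and weak
approximation, there is a rational hyperplane close to all of these for
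which the section $X'$ has $\dim\sing(X')=\dim\sing(X)-1$. Then
$X'_{\mathrm{ns}}$ has points in every completion, including points close
to $x_v$ for $v\in\Sigma$. Since
$X'_{\mathrm{ns}}\subseteq X_{\mathrm{ns}}$, the induction is complete.
\end{proof}

\section{The singular series}\label{s:ss}

One estimate is still outstanding. Its proof rests on Proposition
\ref{pointwise}.

\begin{lem}\label{series}
The series $\sum_qq^{1/10}|A(q)|$ converges.
\end{lem}

\begin{proof}
The function $A$ is multiplicative, and $A(p^j)\ll p^{j(1-n/2)}$ for
$j\le2$, by \cite[Lemma 7]{bhb}. For large $q$ take $P=q^2$ and
$T=q^{1/36}$. Every reduced fraction $a/q$ is $T$-factorable, with $s=q$
and any primes $m_i\sim M_i$ not dividing $q$. By \eqref{eq:poisson},
$$
S(a/q)=(P/q)^nS_{a,q}(\ma0)\int\omega(\x)\dd\x+O(1).
$$
Proposition \ref{pointwise} now gives
$A(q)\ll q^{1-55/36+\ve}\ll q^{-1/2}$. Hence
$$
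\sum_{j\ge1}p^{j/10}|A(p^j)|\ll p^{-6/5},
$$
and the lemma follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{birch} B.J. Birch, Forms in many variables.
\emph{Proc. Roy. Soc. Ser. A} \textbf{265} (1962), 245--263.

\bibitem{bbgw} D. Bonolis, T. Browning, J. Glas and V.Y. Wang, The
Artin--Davenport conjecture on cubic forms. arXiv:2610.08226.

\bibitem{bhb} T.D. Browning and D.R. Heath-Brown, Rational points on
quartic hypersurfaces. \emph{J. reine angew. Math.} \textbf{629} (2009),
37--88.

\bibitem{bp} T.D. Browning and S. Prendiville, Improvements in Birch's
theorem on forms in many variables. \emph{J. reine angew. Math.}
\textbf{731} (2017), 203--234.

\bibitem{deligne} P. Deligne, La conjecture de Weil, I.
\emph{Publ. Math. IH\'ES} \textbf{43} (1974), 273--307.

\bibitem{dw1} Y. Diao and L. Wurzinger, Improved bounds in Birch's
theorem for forms in many variables. arXiv:2609.00757.

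\bibitem{dw2} Y. Diao and L. Wurzinger, Forms and polynomial covers in
many variables. arXiv:2611.33114.

\bibitem{hart} R. Hartshorne, \emph{Algebraic geometry}. Springer, 1977.

\bibitem{hb-10} D.R. Heath-Brown, Cubic forms in ten variables.
\emph{Proc. London Math. Soc.} \textbf{47} (1983), 225--257.

\bibitem{hb-india} D.R. Heath-Brown, The density of rational points on
non-singular hypersurfaces. \emph{Proc. Indian Acad. Sci. Math. Sci.}
\textbf{104} (1994), 13--29.

\bibitem{hooley-9} C. Hooley, On nonary cubic forms.
\emph{J. reine angew. Math.} \textbf{386} (1988), 32--98.

\bibitem{hooley} C. Hooley, On the number of points on a complete
intersection over a finite field (with an appendix by N.M. Katz).
\emph{J. Number Theory} \textbf{38} (1991), 338--358.

\bibitem{jutila} M. Jutila, Transformations of exponential sums.
\emph{Proceedings of the Amalfi Conference on Analytic Number Theory},
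263--270, Univ. Salerno, 1992.

\bibitem{katz} N.M. Katz, Estimates for ``singular'' exponential sums.
\emph{Int. Math. Res. Not.} (1999), no. 16, 875--899.

\bibitem{marmon1} O. Marmon, The density of integral points on complete
intersections. \emph{Q. J. Math.} \textbf{59} (2008), 29--53.

\bibitem{marmon2} O. Marmon, The density of integral points on
hypersurfaces of degree at least four. \emph{Acta Arith.} \textbf{141}
(2010), 211--240.

\bibitem{mv} O. Marmon and P. Vishe, On the Hasse principle for quartic
hypersurfaces. \emph{Duke Math. J.} \textbf{168} (2019), 2727--2799.

\bibitem{stein} E.M. Stein, \emph{Harmonic analysis}. Princeton
University Press, 1993.

\bibitem{young} M.P. Young, The large sieve for self-dual Eisenstein
series of varying levels. arXiv:2208.03358.

\end{thebibliography}
\end{document}
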